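\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{a4wide}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[theorem]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\yy}{\mathfrak{y}}

\begin{document}

\title[Quadratic fields of \(3\)-class rank two]
{Infinitely many quadratic fields of \(3\)-class rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11R29, 11R11, 11R16; Secondary 11R34, 11R37, 11F72, 11F80}
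\keywords{\(3\)-class groups, quadratic fields, cubic fields, mirror theorem,
second \(3\)-class groups, Hermitian lattices, Hecke operators}


\begin{abstract}
We prove that infinitely many complex quadratic fields
and infinitely many real quadratic fields
have a class group of \(3\)-rank exactly two.
More precisely, the \(3\)-class ranks of the mirror fields
\(\Q(\sqrt{D})\) and \(\Q(\sqrt{-3D})\), \(D>0\),
take each of the values \((1,2)\) and \((2,2)\) infinitely often.
Hence infinitely many fundamental discriminants of either sign
belong to exactly four cubic fields,
and infinitely many quadratic fields of either signature
have a non-abelian second \(3\)-class group with two generators.
The proof counts closed chains of ternary Hermitian lattices over \(\Q(\sqrt{-3})\) modulo \(3\),
with a weight that vanishes unless an associated complex quadratic field has \(3\)-class rank two.
Galois representations for \(\mathrm{U}(3)\) then turn one such field into infinitely many.
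\end{abstract}

\maketitle


\section{Introduction}
\label{s:Intro}

Let \(K\) be a number field and \(\Cl_3(K)\) its \(3\)-class group.
The dimension \(\mathrm{r}_3(K)\) of \(\Cl_3(K)/\Cl_3(K)^3\) over \(\F_3\)
is the \textit{\(3\)-class rank} of \(K\).
If \(\mathrm{F}_3^2(K)\) denotes the second Hilbert \(3\)-class field of \(K\),
then \(\mathrm{r}_3(K)\) is also the minimal number of generators of the
\textit{second \(3\)-class group} \(G=\Gal(\mathrm{F}_3^2(K)\vert K)\).
For \(\mathrm{r}_3(K)\le 1\), the \(3\)-class field tower of \(K\) stops at the first stage.
For a complex quadratic field with \(\mathrm{r}_3(K)\ge 3\), it is infinite,
by a theorem of Koch and Venkov \cite{KoVe}.
Thus a complex quadratic field with a finite non-abelian \(3\)-class field tower must have rank two.

Quadratic fields of \(3\)-class rank two have been studied since Scholz and Taussky \cite{SoTa}.
Mayer \cite{Ma} analysed \(G\) for \(4\,596\) such fields with \(3\)-class group of type \((3,3)\),
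and the heuristics of Cohen and Lenstra \cite{CoLe} and of Boston, Bush, and Hajir \cite{BBH}
predict limiting frequencies for their class groups and tower groups.
To our knowledge, however, it has not been proved that there are infinitely many of these fields.

The known results go in two directions.
On the one hand, Davenport and Heilbronn \cite{DaHe} showed that rank zero has positive lower density.
On the other hand, explicit families give lower bounds for the rank.
Yamamoto \cite{Ya} found infinitely many complex quadratic fields of rank at least two,
Craig \cite{Cr} reached rank at least four,
and rank at least five is treated by Kulkarni and Levin \cite{KuLe},
where further references are given.
These families are thin, and their construction does not bound the rank from above.
For cubic fields and the prime \(2\), the exact rank one was obtained recently
by Bhargava, Shankar, Siad, and Swaminathan \cite{BSSS}.

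Our purpose is to prove, unconditionally, that
\textit{infinitely many complex and infinitely many real quadratic fields
have \(3\)-class rank exactly two}
(theorem \ref{t:Main}).

In section \ref{s:Inv} we attach two finite groups \(B(L)\) and \(C(L)\)
to a totally real cubic field \(L\).
The second is a ray class group of the norm one torus \(T\) of \(L(\sqrt{-3})\vert L\).
Section \ref{s:Rank} relates these groups to the \(3\)-class rank of \(\Q(\sqrt{-3D})\),
where \(\Q(\sqrt{D})\) is the quadratic resolvent of \(L\).
If \(C(L)\) is generated modulo cubes by two elements of a special shape, the rank is at most two.
The same condition forbids total ramification of \(L\) outside \(3\),
so that a suitable rational point of \(T\) forces the rank to be at least two.

In section \ref{s:Chains} we count such points
as elements of a definite unitary group in three variables.
The count \(w(\yy)\in\F_3\) depends on a prime \(\yy\) of \(\Q(\sqrt{-3})\),
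and it is weighted so that only fields \(L\) with the above property contribute.
We show that \(w(\yy)\) is governed by the Frobenius class of \(\yy\) in a fixed field.
In section \ref{s:Prop} we arrange that one known field is the only contributor for one prime,
and obtain new fields from Chebotarev's theorem.
Section \ref{s:Ex} supplies two initial fields and draws the conclusions.

Trace formulas modulo a prime were used to prove the indivisibility of class numbers by Hartung \cite{Hr}
and, together with Galois representations, by Wiles \cite{Wi}.
The passage from one non-vanishing Fourier coefficient to infinitely many
is familiar from Ono and Skinner \cite{OnSk}.
Our weight has the shape of a class number times the regulator of Gross \cite{Gr},
for whose description by cup products see Dasgupta and Spie\ss\ \cite{DaSp}.
Its vanishing in the presence of totally ramified primes is analogous to
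the divisibility of Kolyvagin systems by Tamagawa numbers \cite{Bk}.


\section{The invariants \(B(L)\), \(C(L)\) of cubic fields}
\label{s:Inv}

Throughout, \(k=\Q(\sqrt{-3})\), and a primitive cube root of unity in \(k\) is fixed.
We write \(R_p=R\otimes\Q_p\) for a \(\Q\)-algebra \(R\),
and \(A/3\) for the quotient of an abelian group \(A\) by its cubes.
The localisation at \(p\) of a Galois cohomology class \(\xi\) over \(\Q\) is denoted by \(\xi_p\).
A class is unramified at \(p\) if it vanishes on the inertia group.


\subsection{Mirror pairs}
\label{ss:Mirror}

A \textit{mirror pair} \(K=(K^+,K^-)\) consists of
\(K^+=\Q(\sqrt{D})\) and \(K^-=\Q(\sqrt{-3D})\)
for a fundamental discriminant \(D>1\).
We put \(r^\pm=r^\pm(K)=\mathrm{r}_3(K^\pm)\).
The mirror theorem of Scholz \cite{So1} states that \(r^+\le r^-\le r^++1\).

Let \(M\) be the Galois module of order \(3\) given by the character of \(K^+\).
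Then \(M\otimes\mu_3\) is given by the character of \(K^-\).
For \(F=\Q\) or \(F=\Q_p\), Kummer theory identifies \(\HH^1(F,M)\)
with the minus part of \((K^-\otimes F)^\times/3\).
A class in \(\HH^1(\Q_3,M)\) is called \textit{flat} if it is represented by a unit.
Unramified classes are flat.

\begin{definition}
\label{d:Sel}
Let \(\Sel(K)\) be the group of classes in \(\HH^1(\Q,M)\)
which are unramified outside \(3\) and flat at \(3\).
\end{definition}

These are the classes of the numbers in \(K^-\) which generate the cube of an ideal.
Since \(K^-\ne k\), all units of \(K^-\) are cubes, and so
\[\dim\Sel(K)=r^-.\]
By class field theory, the classes in \(\Sel(K)\) which are unramified at \(3\)
form the group \(\Hom(\Cl(K^+),\F_3)\) of dimension \(r^+\).
Likewise, the everywhere unramified classes in \(\HH^1(\Q,M\otimes\mu_3)\)
form the group \(\Hom(\Cl(K^-),\F_3)\) of dimension \(r^-\).


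\subsection{Cubic fields and their tori}
\label{ss:Tori}

Up to the end of section \ref{s:Prop},
cubic fields are totally real and non-Galois.
Let \(L\) be such a field and \(N\) its Galois closure.
The quadratic subfield \(K^+\) of \(N\) determines the mirror pair \(K\) of \(L\).
The permutation module \(P=\F_3^3\) on the three embeddings of \(L\) is self-dual and has the filtration
\[0\subset\F_3\subset I\subset P,\qquad I/\F_3\simeq M,\qquad P/I\simeq\F_3,\]
where \(\F_3\) is the diagonal and \(I\) consists of the vectors with sum zero.
For \(F=\Q\) or \(F=\Q_p\), we obtain an exact sequence
\begin{equation}
\label{e:Seq}
\F_3\longrightarrow\HH^1(F,M)\stackrel{j}{\longrightarrow}\HH^1(F,P/\F_3)\longrightarrow\HH^1(F,\F_3).
\end{equation}
Let \(\psi_L\in\HH^1(\Q,M)\) be the image of \(1\).
It is the class of the set of embeddings of \(L\), viewed as a torsor under \(M\).
Hence \(\psi_L\ne 0\),
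the class \(\psi_{L,p}\) is non-zero if and only if \(L_p\) is a field,
and \(\psi_L\) is ramified at \(p\) if and only if \(p\) is totally ramified in \(L\).
The map \(L\mapsto\pm\psi_L\) is a bijection from the isomorphism classes of cubic fields with mirror pair \(K\)
to the non-zero classes in \(\HH^1(\Q,M)\) up to sign.

Put \(E=Lk\), denote its complex conjugation by a bar,
and let \(T\) be the torus over \(\Q\) with
\[T(F)=\lbrace t\in(E\otimes F)^\times\mid t\bar t=1\rbrace.\]
By Hilbert's theorem \(90\), these are the elements \(\alpha/\bar\alpha\),
so \(T\) has weak approximation.
The \(3\)-torsion of \(T\) is \(P\), and \(\HH^1(F,T)\) is killed by \(2\).
Therefore
\[T(F)/3=\HH^1(F,P),\qquad(L\otimes F)^\times/3=\HH^1(F,P\otimes\mu_3).\]
In particular, \(T(\Q)/3\) is the group of cubic Galois characters of \(L\).
Local duality gives perfect pairings
\[\langle\ ,\ \rangle_p:\ L_p^\times/3\times T(\Q_p)/3\longrightarrow\F_3.\]

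Let \(T(\Z_p)\) be the maximal compact subgroup of \(T(\Q_p)\).
For \(p\ne 3\), the extension \(E\vert L\) is unramified above \(p\).
By Lang's theorem, the image of \(T(\Z_p)\) is then the group of unramified classes.
Its annihilator consists of those \(\theta\in L_p^\times/3\) whose valuations are divisible by \(3\),
that is, of the unramified classes.

If a prime \(\ell\) splits completely in \(E\), then
a prime of \(k\) above \(\ell\) and an ordering of its three prime divisors in \(E\)
identify \(T(\Q_\ell)\) with \((\Q_\ell^\times)^3\).

\begin{definition}
\label{d:Coroot}
A \textit{coroot element} at \(\ell\) is an element \(a\in T(\Q_\ell)\subset T(\Af)\)
which equals \((\ell,\ell^{-1},1)\) under one of these identifications.
\end{definition}

Since such an element has norm \(1\) in \(k_\ell\), we have
\begin{equation}
\label{e:Genus}
\langle q,a\rangle_\ell=0\quad\text{ for all }q\in\Q^\times.
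\end{equation}


\subsection{The local condition at \(3\)}
\label{ss:Three}

\begin{definition}
\label{d:Adm}
\(L\) is \textit{admissible} if \(L_3\) is a field and \(\psi_{L,3}\) is flat.
\end{definition}

This depends only on \(L_3\).
For admissible \(L\), the algebra \(E_3\) is a field.
So \(T(\Q_3)\) is compact and its \(3\)-torsion is the group \(\mu_3\subset k\).

Neither \(\Q\) nor \(\Q_3\) contains \(\mu_3\).
For these two fields \(F\), the group \(\HH^1(F,I\otimes\mu_3)\) is therefore
the kernel of the norm map on \((L\otimes F)^\times/3\),
and we have an exact sequence
\begin{equation}
\label{e:Dual}
F^\times/3\longrightarrow\HH^1(F,I\otimes\mu_3)\longrightarrow\HH^1(F,M\otimes\mu_3)\longrightarrow\HH^2(F,\mu_3).
\end{equation}
Let \(\tilde H\subset L_3^\times/3\) be the preimage in \(\HH^1(\Q_3,I\otimes\mu_3)\)
of the unramified classes in \(\HH^1(\Q_3,M\otimes\mu_3)\).
It contains the classes of \(2\) and \(3\).

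\begin{proposition}
\label{p:Hyper}
If \(L\) is admissible, then the class of \(3\) in \(\tilde H\) is non-trivial,
and \(\tilde H=H\times\langle 3\rangle\) for a subgroup \(H\)
which contains the image of \(\Z_3^\times\).
\end{proposition}

\begin{proof}
The group \(\Z_3^\times/3\) is generated by \(2\),
so we must show that no number \(n\in\lbrace 3,6,12\rbrace\) is a cube in \(L_3\).
Otherwise \(L_3\simeq\Q_3(\sqrt[3]{n})\).
Then \(M\simeq\mu_3\) over \(\Q_3\), and \(\pm\psi_{L,3}\) is the Kummer class of \(n\),
which is not flat.
\end{proof}

An admissible field will always be equipped with such a subgroup \(H\).
Let \(T^0\subset T(\Af)\) be the compact open subgroup whose component at \(p\ne 3\) is \(T(\Z_p)\)
and whose component at \(3\) is the annihilator of \(H\) in \(T(\Q_3)\).

\begin{definition}
\label{d:BC}
For admissible \(L\), put
\[C(L)=T(\Q)\backslash T(\Af)/T^0,\qquad
B(L)=\lbrace\theta\in L^\times/3\mid\theta\text{ is unramified outside }3,\ \theta_3\in H\rbrace.\]
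\end{definition}

The group \(C(L)\) is finite.

\begin{proposition}
\label{p:Duality}
The sum of the local pairings induces an isomorphism \(B(L)\simeq\Hom(C(L),\F_3)\).
\end{proposition}

\begin{proof}
By the Poitou--Tate sequence for \(P\) \cite[(8.6.10)]{NSW},
every continuous character \(T(\Af)\to\F_3\) which is trivial on \(T(\Q)\)
has the form \(t\mapsto\sum_p\langle\theta,t_p\rangle_p\) with \(\theta\in L^\times/3\).
The class \(\theta\) is unique, since an element which is locally a cube everywhere is a cube.
The character is trivial on \(T^0\) if and only if \(\theta\in B(L)\).
\end{proof}


\section{Bounds for the \(3\)-class rank of the mirror field}
\label{s:Rank}

Suppose that a prime \(p\ne 3\) is not totally ramified in \(L\).
Then its inertia group acts on \(P\) and \(P\otimes\mu_3\) through a group of order at most \(2\).
So every exact sequence \(0\to Y^\prime\to Y\to Y^{\prime\prime}\to 0\)
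of subquotients of these modules splits over the inertia group.
We shall use three consequences.

\begin{itemize}
\item[(a)]
A class in \(\HH^1(\Q_p,Y^\prime)\) is unramified if its image in \(\HH^1(\Q_p,Y)\) is.
\item[(b)]
Every unramified class in \(\HH^1(\Q_p,Y^{\prime\prime})\) lifts to \(\HH^1(\Q_p,Y)\).
\item[(c)]
If a class in \(\HH^1(\Q_p,Y)\) has unramified image in \(\HH^1(\Q_p,Y^{\prime\prime})\),
then its restriction to the inertia group comes from a Frobenius invariant class with values in \(Y^\prime\).
\end{itemize}


\subsection{The upper bound}
\label{ss:Upper}

\begin{proposition}
\label{p:B}
Let \(L\) be admissible.
\begin{enumerate}
\item
A prime \(q\ne 3\) which is totally ramified in \(L\) defines a non-trivial element of \(B(L)\).
\item
If there is no such prime, then \(B(L)\simeq\Hom(\Cl(K^-),\F_3)\),
and no non-trivial element of \(B(L)\) is represented by a rational number.
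\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item
The number \(q\) generates the cube of an ideal of \(L\),
and its class at \(3\) lies in \(H\) because \(q\in\Z_3^\times\).
It is not a cube in \(L\), since \(L\) is totally real.

\item
Define \(\tilde B\) like \(B(L)\), with \(\tilde H\) in place of \(H\).
Then \(\tilde B=B(L)\times\langle 3\rangle\).
For \(\theta\in\tilde B\), the norm of \(\theta\) has valuations divisible by \(3\) outside \(3\)
and is a cube in \(\Q_3\), so it is a cube in \(\Q\).
Thus \(\tilde B\subset\HH^1(\Q,I\otimes\mu_3)\).
By (a) and the definition of \(\tilde H\),
the image of \(\theta\) in \(\HH^1(\Q,M\otimes\mu_3)\) is unramified everywhere.
We get a homomorphism
\[\tilde B\longrightarrow\Hom(\Cl(K^-),\F_3).\]
By \eqref{e:Dual}, its kernel consists of the classes in \(\tilde B\) of rational numbers.
As no prime other than \(3\) is totally ramified, the kernel is \(\langle 3\rangle\).

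It remains to prove surjectivity.
Take an everywhere unramified class in \(\HH^1(\Q,M\otimes\mu_3)\).
Its image in \(\HH^2(\Q,\mu_3)\) vanishes at all \(p\ne 3\) by (b),
so it is zero by the reciprocity law for the Brauer group.
Let \(\theta\in\HH^1(\Q,I\otimes\mu_3)\) be a lift.
For \(p\ne 3\), by (c), \(\theta\) agrees on the inertia group with the Kummer class of a power of \(p\).
After multiplication by a rational number, \(\theta\) is unramified outside \(3\),
and then \(\theta\in\tilde B\).
\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}
\label{t:Upper}
Let \(L\) be admissible with mirror pair \(K\).
\begin{enumerate}
\item
If \(C(L)/3\) is generated by two coroot elements, then \(\psi_L\in\Sel(K)\) and \(r^-\le 2\).
\item
If \(\psi_L\in\Sel(K)\) and \(r^-=2\), then \(C(L)/3\) is generated by two coroot elements at distinct primes,
which can be chosen outside any given finite set.
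\end{enumerate}
\end{theorem}

\begin{proof}
\begin{enumerate}
\item
A totally ramified prime \(q\ne 3\) would give a non-trivial character of \(C(L)/3\),
by propositions \ref{p:Duality} and \ref{p:B}.
By \eqref{e:Genus}, this character vanishes on both generators, which is absurd.
So \(\psi_L\in\Sel(K)\), and \(r^-=\dim B(L)=\dim C(L)/3\le 2\).

\item
Here \(C(L)/3\) has dimension \(2\).
It suffices to show that \(\theta\in B(L)\) is trivial
if it is orthogonal to all coroot elements outside a finite set of primes,
for then the two generators can be chosen one after the other.

The orthogonality means that the quotient of any two conjugates of \(\theta\)
is a cube at almost all primes of \(Nk\) of absolute degree one.
By Chebotarev's theorem, these quotients are cubes in \(Nk\).
So the image of \(\theta\) in \(\HH^1(\Q,(P/\F_3)\otimes\mu_3)\) vanishes over \(Nk\).
Now \(\HH^1(\Gal(Nk\vert\Q),(P/\F_3)\otimes\mu_3)=0\),
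because the generator of \(\Gal(Nk\vert N)\) is central and acts as \(-1\).
Hence that image is zero, and \(\theta\) comes from \(\HH^1(\Q,\mu_3)=\Q^\times/3\).
By proposition \ref{p:B}, \(\theta\) is trivial.
\qedhere
\end{enumerate}
\end{proof}


\subsection{The lower bound}
\label{ss:Lower}

For \(\xi\in T(F)/3=\HH^1(F,P)\), let \(\xi^\ast\) be its image in \(\HH^1(F,P/\F_3)\).
Recall that the kernel of the map \(j\) in \eqref{e:Seq} is spanned by \(\psi_L\).

\begin{theorem}
\label{t:Lower}
Let \(L\) be a cubic field with mirror pair \(K\) and \(\psi_L\in\Sel(K)\).
\begin{enumerate}
\item
For every \(\pi\in\Sel(K)\), there is a class \(\xi\in T(\Q)/3\), unramified outside \(3\),
with \(\xi^\ast=j(\pi)\).
\item
Let \(\xi\in T(\Q)/3\) be unramified outside \(3\),
and suppose that \(\xi_3^\ast=j(\pi^\prime)\) for a flat class \(\pi^\prime\in\HH^1(\Q_3,M)\).
Then there is \(\pi\in\Sel(K)\) with \(\xi^\ast=j(\pi)\) and \(\pi_3=\pi^\prime\).
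\end{enumerate}
\end{theorem}

\begin{proof}
\begin{enumerate}
\item
The obstruction to lifting \(\pi\) to \(\HH^1(\Q,I)\) lies in \(\HH^2(\Q,\F_3)\).
It vanishes at \(p\ne 3\) by (b), and at \(3\) because \(\HH^2(\Q_3,\F_3)=0\).
Since \(\HH^2(\Q,\F_3)\) embeds in the Brauer group of \(k\), the obstruction is zero.
If a lift is ramified at \(p\ne 3\), then by (c) we have \(p\equiv 1\pmod{3}\),
and the lift agrees on the inertia group with a cubic character of conductor \(p\).
Subtracting these characters, we get a lift which is unramified outside \(3\).
Let \(\xi\) be its image in \(\HH^1(\Q,P)\).

\item
The image of \(\xi^\ast\) in \(\HH^1(\Q,\F_3)\) is unramified outside \(3\) and trivial at \(3\),
hence zero.
So \(\xi^\ast=j(\pi)\) for some \(\pi\), which is unramified outside \(3\) by (a).
The difference \(\pi_3-\pi^\prime\) is a multiple of \(\psi_{L,3}\),
and we subtract the same multiple of \(\psi_L\) from \(\pi\).
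\qedhere
\end{enumerate}
\end{proof}


\section{Closed chains of Hermitian lattices}
\label{s:Chains}


\subsection{Chains and their cubic fields}
\label{ss:Data}

In this section the following data are fixed.

\begin{itemize}
\item[(D1)]
An admissible field \(L_0\), with \(E_0=L_0k\) and torus \(T_0\),
and a totally positive \(b\in L_0\).
We give the \(k\)-space \(V=E_0\) the positive definite Hermitian form
\((v,v^\prime)\mapsto\mathrm{Tr}_{E_0\vert k}(bv\overline{v^\prime})\).
Its unitary group \(\GG\) over \(\Q\) contains \(T_0\).
The maximal order \(\mathcal{O}(E_0)\) is a lattice in \(V\).
\item[(D2)]
A finite set \(\Sigma\) of primes which contains \(3\),
the primes at which \(\mathcal{O}(E_0)\) is not self-dual,
and a prime which splits in \(k\) and is a product of two primes of degrees \(1\) and \(2\) in \(L_0\).
We put \(\Q_\Sigma=\prod_{p\in\Sigma}\Q_p\) and \(Z=T_0(\Q_\Sigma)\).
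Let \(Z^0\subset Z\) be the product of the components of \(T_0^0\) at \(\Sigma\),
and let \(\mu\) be the group of roots of unity of \(k\) which lie in \(Z^0\).
\item[(D3)]
A compact open subset \(W=\prod_{p\in\Sigma}W_p\) of \(Z\) such that
each element of \(W_p\) generates \(E_{0,p}\) over \(k_p\),
and distinct elements of \(W_p\) have distinct characteristic polynomials over \(k_p\).
\item[(D4)]
Coroot elements \(a_1,a_2\in Z\) at two distinct primes of \(\Sigma\).
They form an oriented basis of a subgroup \(A\simeq\Z^2\) of \(Z\).
\item[(D5)]
A continuous surjective homomorphism \(\lambda:Z^0\to\F_3^2\) which is trivial on \(\mu\).
\end{itemize}

Let \(\mathcal{M}\) be the orbit of the family \((\mathcal{O}(E_0)\otimes\Z_p)_{p\notin\Sigma}\)
under the group of finite adelic points of \(\GG\) outside \(\Sigma\).
Its elements are families \(\Lambda=(\Lambda_p)_{p\notin\Sigma}\) of self-dual lattices.
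Since \(\GG(\mathbb{R})\) is compact, \(\GG(\Q)\) is discrete and cocompact in \(\GG(\Af)\).
Hence
\[X=\GG(\Q)\backslash(\GG(\Q_\Sigma)\times\mathcal{M})\]
is a profinite space with a right action of \(\GG(\Q_\Sigma)\).

By \(\yy\) we always denote a prime of \(k\) above a rational prime \(y\notin\Sigma\) which splits in \(k\).
Then \(V\otimes\Q_y=V_{\yy}\oplus V_{\bar{\yy}}\),
and projection to \(V_{\yy}\) is a bijection from the self-dual lattices to all lattices in \(V_{\yy}\).
We call \(\Lambda^\prime\) a \textit{\(\yy\)-neighbour} of \(\Lambda\)
if the two agree outside \(y\) and \(\Lambda^\prime_{\yy}\) is a sublattice of index \(y\) in \(\Lambda_{\yy}\).

\begin{definition}
\label{d:Chain}
A \textit{closed chain} at \(\yy\) is a tuple \((\gamma,g,\Lambda_0,\Lambda_1,\Lambda_2,\Lambda_3)\)
with \(\gamma\in\GG(\Q)\), \(g\in\GG(\Q_\Sigma)\), and \(\Lambda_i\in\mathcal{M}\), such that
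\[\Lambda_{i+1}\text{ is a }\yy\text{-neighbour of }\Lambda_i\text{ for }0\le i\le 2,
\qquad\Lambda_3=\gamma\Lambda_0,\qquad g^{-1}\gamma g\in W.\]
An element \(\delta\in\GG(\Q)\) maps it to \((\delta\gamma\delta^{-1},\delta g,\delta\Lambda_0,\ldots,\delta\Lambda_3)\).
Let \(\mathcal{Y}(\yy)\) be the set of \(\GG(\Q)\)-orbits.
The group \(Z\) acts on it by right multiplication of \(g\),
and we put \(\Omega(\yy)=\mathcal{Y}(\yy)/Z^0\).
\end{definition}

Sending a chain to \((g,\Lambda_0)\) defines a \(Z\)-equivariant map \(\mathcal{Y}(\yy)\to X\),
by which we regard functions on \(X\) as functions on \(\mathcal{Y}(\yy)\).

By (D3), the element \(g^{-1}\gamma g\) is determined by \(\gamma\),
and its centraliser is \(Z\).
So \(\gamma\) determines the coset \(gZ\).
It follows that \(\Omega(\yy)\) is finite.
Indeed, we may take \((g,\Lambda_0)\) in a fixed compact set.
Then \(\gamma\) lies in a compact subset of \(\GG(\Af)\), hence in a finite set,
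and for each \(\gamma\) only finitely many cosets \(gZ^0\) occur.

\begin{proposition}
\label{p:Field}
\begin{enumerate}
\item
For a closed chain, the algebra \(k\lbrack\gamma\rbrack\) equals \(E=Lk\) for an admissible cubic field \(L\),
and the centraliser of \(\gamma\) in \(\GG\) is the torus \(T\) of \(L\).
Conjugation by \(g\) gives isomorphisms \(L_p\simeq L_{0,p}\) for \(p\in\Sigma\),
which depend only on \(\gamma\).
\item
The stabiliser in \(Z^0\) of any point of \(X\) or of \(\mathcal{Y}(\yy)\) is \(\mu\).
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item
The algebra \(E=k\lbrack\gamma\rbrack\) is stable under the adjoint involution,
which maps \(\gamma\) to \(\gamma^{-1}\).
If \(L\) is the fixed algebra, then \(E=L\otimes k\).
By (D3), conjugation by \(g\) identifies \(E_p\) with \(E_{0,p}\) and \(L_p\) with \(L_{0,p}\) for \(p\in\Sigma\),
and this depends only on \(gZ\).
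Since \(L_3\) is a field of degree \(3\), so is \(L\).
It is totally real because the form is positive definite,
and it is not Galois by (D2).
Admissibility depends only on \(L_3\).
Finally, \(V\) has dimension one over \(E\), so the centraliser of \(\gamma\) is \(T\).

\item
Clearly \(\mu\) fixes every point.
Suppose that \(z\in Z^0\) fixes the class of \((g,\Lambda)\) in \(X\).
Then \(\delta g=gz\) and \(\delta\Lambda=\Lambda\) for some \(\delta\in\GG(\Q)\).
This \(\delta\) lies in a compact subgroup of \(\GG(\Af)\), so it has finite order.
The algebra \(k\lbrack\delta\rbrack\) embeds in the field \(E_{0,3}\).
It is therefore an abelian field extension of \(k\),
of degree \(1\) or \(3\) because it acts on \(V\).
Degree \(3\) would give \(k\lbrack\delta\rbrack_p\simeq E_{0,p}\) for all \(p\in\Sigma\),
which is impossible at the last prime named in (D2).
So \(\delta\) is a scalar and \(z\in\mu\).
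The claim for \(\mathcal{Y}(\yy)\) follows.
\qedhere
\end{enumerate}
\end{proof}

We use the isomorphisms in (1) to transport the subgroup \(H\) from \(L_0\) to \(L\)
and to identify \(T(\Q_\Sigma)\) with \(Z\).
Then \(a_1,a_2\) are coroot elements for \(L\),
and \(Z^0\) is the product of the components of \(T^0\) at \(\Sigma\).


\subsection{The weighted count}
\label{ss:Weight}

For \(\eta\in\mathcal{Y}(\yy)\), the subgroup \(A_\eta=\lbrace a\in A\mid\eta a\in\eta Z^0\rbrace\)
has finite index in \(A\).
For \(a\in A_\eta\), write \(\eta a=\eta z\) with \(z\in Z^0\) and put \(m_\eta(a)=\lambda(z)\).
By proposition \ref{p:Field}, this defines a homomorphism \(m_\eta:A_\eta\to\F_3^2\).

\begin{definition}
\label{d:Weight}
The \textit{regulator} of \(\eta\) is \(R(\eta)=\det(m_\eta(e_1),m_\eta(e_2))\in\F_3\),
where \(e_1,e_2\) is a positively oriented basis of \(A_\eta\).
We put
\[w(\yy)=\sum_{\eta\in\Omega(\yy)/A}R(\eta)\in\F_3.\]
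\end{definition}

The regulator depends only on the stabiliser of \(\eta\) in \(Z\).
It is therefore preserved by every \(Z\)-equivariant permutation.
In particular, it is constant on \(Z\)-orbits, so that the sum is well defined.

\begin{theorem}
\label{t:Nonzero}
If \(w(\yy)\ne 0\), then there is a closed chain at \(\yy\)
whose element \(\gamma\) and cubic field \(L\) have the following properties.
\begin{enumerate}
\item
\(C(L)/3\) is generated by \(a_1\) and \(a_2\).
\item
The class of \(\gamma\) in \(T(\Q)/3\) is unramified outside \(\Sigma\).
\item
The prime \(y\) is not inert in \(L\).
\end{enumerate}
\end{theorem}

\begin{proof}
Let \(\mathcal{Y}_\gamma\subset\mathcal{Y}(\yy)\) consist of the classes of chains with a given element \(\gamma\),
and let \(\Omega_\gamma\) be its image in \(\Omega(\yy)\).
The group \(T(\Af)\) acts on \(\mathcal{Y}_\gamma\) by left multiplication of \(g\) and of the \(\Lambda_i\).
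This action extends that of \(Z=T(\Q_\Sigma)\),
so the regulator is constant on its orbits.

Let \(O\) be an orbit of \(T(\Af)\) in \(\Omega_\gamma\).
The stabiliser of a point of \(O\) is generated by \(T(\Q)\), \(Z^0\),
and the elements with trivial components at \(\Sigma\) which fix all \(\Lambda_i\).
It is contained in \(T(\Q)T^0\).
So \(O\) is a principal homogeneous space under a finite quotient \(C_O\) of \(T(\Af)\) which maps onto \(C(L)\).
Its contribution to \(w(\yy)\) is
\begin{equation}
\label{e:Orbit}
w(O)=(C_O:\text{image of }A)\cdot R(\eta),\qquad\eta\in O.
\end{equation}
If \(w(O)\ne 0\), then the index is prime to \(3\), and (1) holds.

Next consider the rotation
\[\varrho(\gamma,g,\Lambda_0,\Lambda_1,\Lambda_2,\Lambda_3)=(\gamma,g,\Lambda_1,\Lambda_2,\Lambda_3,\gamma\Lambda_1).\]
It is a permutation of \(\mathcal{Y}_\gamma\) which commutes with \(T(\Af)\),
so \(w(\varrho O)=w(O)\).
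The element \(\gamma\) fixes the components of the \(\Lambda_i\) outside \(y\).
Hence \(\varrho^3\) is the action of \(\gamma\in T(\Q_y)\), and \(\varrho^3O=O\).
The orbits with \(\varrho O\ne O\) thus come in triples, whose contributions cancel in \(\F_3\).
Since \(w(\yy)\ne 0\), there are \(\gamma\) and \(O\) with \(w(O)\ne 0\) and \(\varrho O=O\).

For a chain in this orbit, there is \(t\in T(\Q_y)\) with \(t\Lambda_{i,y}=\Lambda_{i+1,y}\) for \(0\le i\le 2\).
Then \(\gamma t^{-3}\) fixes \(\Lambda_{0,y}\), whence \(\gamma\in t^3\,T(\Z_y)\).
At the other primes \(p\notin\Sigma\) we have \(\gamma\in T(\Z_p)\).
This proves (2).
Finally, the \(\yy\)-component of \(t\) is an element of \(E\otimes_kk_{\yy}\simeq L_y\) whose norm has valuation one.
No such element exists if \(y\) is inert in \(L\), which proves (3).
\end{proof}


\subsection{Dependence on the prime \(\yy\)}
\label{ss:Frob}

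Let \(\Theta_{\yy}\) be the Hecke operator on locally constant functions \(\varphi:X\to\overline{\Q}_3\) given by
\[(\Theta_{\yy}\varphi)(g,\Lambda)=\sum_{\Lambda^\prime}\varphi(g,\Lambda^\prime),\]
where \(\Lambda^\prime\) runs over the \(\yy\)-neighbours of \(\Lambda\).
The functions fixed by a compact open subgroup of \(\GG(\Q_\Sigma)\) form a space of finite dimension.
On it, the \(\Theta_{\yy}\) are commuting operators defined over \(\Q\),
and \(\Theta_{\bar{\yy}}\) is adjoint to \(\Theta_{\yy}\) for the natural positive definite form.
So they are simultaneously diagonalisable.
We need the following known theorem, which is the only result on automorphic forms used in this paper.

\begin{theorem}
\label{t:Galois}
For each system \((\nu(\yy))_{\yy}\) of simultaneous eigenvalues of the \(\Theta_{\yy}\),
there is a continuous representation \(\rho_\nu:\Gal(\overline{\Q}\vert k)\to\mathrm{GL}_3(\overline{\Q}_3)\),
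unramified at all primes of \(k\) outside \(\Sigma\), such that
\(\nu(\yy)\) is the trace under \(\rho_\nu\) of the geometric Frobenius at \(\yy\), for every \(\yy\).
\end{theorem}

This is due to Rogawski \cite{Ro} and Blasius and Rogawski \cite[Th.1.9.1]{BlRo};
see \cite[\S 3.2]{BeCh} for the formulation for definite groups.
The assertion at each individual prime outside \(\Sigma\) also follows by applying
the local-global compatibility of \cite{ChHa,Sh}
to the constituents of Rogawski's base change to \(\mathrm{GL}_3\) over \(k\).

\begin{theorem}
\label{t:Frob}
There is a finite Galois extension \(k^\prime\vert k\), unramified outside \(\Sigma\),
such that \(w(\yy)\) depends only on the Frobenius class of \(\yy\) in \(\Gal(k^\prime\vert k)\).
\end{theorem}

\begin{proof}
We first express \(w(\yy)\) as the sum over \(\Omega(\yy)\) of a function on \(X\) which is independent of \(\yy\).
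By proposition \ref{p:Field}, the finite group \(Z^0/\ker\lambda\) acts freely on the profinite space \(X/\ker\lambda\).
This action has an open and closed fundamental domain.
Hence there is a locally constant map \(s:X\to\F_3^2\) with
\(s(xz)=s(x)+\lambda(z)\) for \(z\in Z^0\).
For \(a\in A\), put
\[(c_1(a,x),c_2(a,x))=s(xa)-s(x),\]
\[f(x)=c_1(a_1,x)\,c_2(a_2,xa_1)-c_1(a_2,x)\,c_2(a_1,xa_2).\]
These functions of \(x\) are locally constant,
and they are \(Z^0\)-invariant because \(Z\) is commutative.

The \(A\)-orbit of \(\eta\) in \(\Omega(\yy)\) is \(A/A_\eta\).
We view it as the vertex set of the real torus \((A\otimes\mathbb{R})/A_\eta\),
divided into the triangles
\(\lbrack x,xa_1,xa_1a_2\rbrack\) and \(\lbrack x,xa_2,xa_1a_2\rbrack\).
The sum of the former minus the sum of the latter is the fundamental cycle.
Assigning \(c_i(a,x)\) to the edge \(\lbrack x,xa\rbrack\) defines a \(1\)-cocycle,
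whose class in \(\Hom(A_\eta,\F_3)\) is the \(i\)th component of \(m_\eta\).
The sum of \(f\) over \(A/A_\eta\) is the value of the cup product \(c_1\cup c_2\) on the fundamental cycle.
On a torus, this value is the determinant \(R(\eta)\).
Therefore \(w(\yy)\) is the residue class of the integer
\[\tilde w(\yy)=\sum_{\eta\in\Omega(\yy)}\tilde f(\eta),\]
where \(\tilde f\) is the lift of \(f\) with values in \(\lbrace 0,1,2\rbrace\).

Next we express \(\tilde w(\yy)\) as a trace.
Choose a compact open subgroup \(J\subset\GG(\Q_\Sigma)\) so small
that it acts freely on \(X\), fixes \(\tilde f\), and satisfies \(Z^\prime=J\cap Z\subset Z^0\).
Give \(J\) volume one.
The set
\[\mathcal{W}=\lbrace\kappa^{-1}t\kappa\mid t\in W,\ \kappa\in J\rbrace\]
is compact.
It is open in \(\GG(\Q_\Sigma)\),
because conjugation is a submersion at the regular elements of a maximal torus.
For \(x\in X\) represented by \((g,\Lambda_0)\),
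let \(n(x)\) be the number of tuples \((\gamma,\Lambda_1,\Lambda_2,\Lambda_3)\)
which satisfy definition \ref{d:Chain} with \(\mathcal{W}\) in place of \(W\).
This function is \(J\)-invariant.
If \(g^{-1}\gamma g\in\mathcal{W}\), then by (D3)
the elements of \(gJ\) which conjugate \(\gamma\) into \(W\) form exactly one coset of \(Z^\prime\).
Since \(J\) acts freely on \(X\), we obtain, with proposition \ref{p:Field},
\begin{equation}
\label{e:Trace}
\int_X\tilde f(x)\,n(x)\,dx=\sum_{\eta\in\mathcal{Y}(\yy)/Z^\prime}\tilde f(\eta)
=(Z^0:\mu Z^\prime)\,\tilde w(\yy).
\end{equation}

Define an operator \(\Phi\), independent of \(\yy\), by
\((\Phi\varphi)(x)=\tilde f(x)\int_{\mathcal{W}}\varphi(xh)\,dh\).
Its image lies in the finite dimensional space of functions fixed by
an open subgroup \(J^\prime\subset J\) with \(J^\prime\mathcal{W}=\mathcal{W}\).
The integral kernel of \(\Phi\,\Theta_{\yy}^3\) has the value \(\tilde f(x)\,n(x)\) at \((x,x)\).
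So the left side of \eqref{e:Trace} is the trace of \(\Phi\,\Theta_{\yy}^3\) on that space.
In a basis of simultaneous eigenvectors, we find
\[\tilde w(\yy)=\sum_\nu d_\nu\,\nu(\yy)^3,\]
with finitely many systems of eigenvalues \(\nu\) and constants \(d_\nu\in\overline{\Q}_3\) independent of \(\yy\).

By theorem \ref{t:Galois}, the function \(\sum_\nu d_\nu(\mathrm{tr}\,\rho_\nu)^3\)
is a continuous class function on the Galois group of the maximal extension of \(k\) unramified outside \(\Sigma\).
Its value at the geometric Frobenius of \(\yy\) is the integer \(\tilde w(\yy)\).
These elements are dense, so all values lie in \(\Z_3\).
The reduction modulo \(3\) factors through a finite quotient \(\Gal(k^\prime\vert k)\).
\end{proof}


\section{Propagation of the \(3\)-class rank two}
\label{s:Prop}

\begin{theorem}
\label{t:Prop}
Let \(K_0\) be a mirror pair with \(r^-(K_0)=2\).
Suppose that there is a cubic field \(L_0\) with mirror pair \(K_0\)
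such that \(\psi_{L_0}\in\Sel(K_0)\) and \(3\) is inert or totally ramified in \(L_0\).
Let \(p_0\ge 5\) be a prime which ramifies in \(K_0^+\),
and let \(\Sigma_0\) be a finite set of primes with \(p_0\notin\Sigma_0\).

Then there are infinitely many mirror pairs \(K\) such that
\[r^-(K)=2,\qquad r^+(K)=r^+(K_0),\qquad K^+_p\simeq K^+_{0,p}\ \text{ for all }p\in\Sigma_0.\]
\end{theorem}

\begin{proof}
Assume that there are only finitely many such pairs.
Then the set \(\mathcal{F}\) of cubic fields \(L\) whose mirror pair \(K\) is one of them
and which satisfy \(\psi_L\in\Sel(K)\) is finite, up to isomorphism.
The field \(L_0\) is admissible.
We shall choose data (D1)--(D5) for which \(w\) does not vanish identically,
and derive a contradiction.

\begin{enumerate}

\item
\textit{The element \(\gamma_0\).}
Complete \(\psi_0=\psi_{L_0}\) to a basis \(\psi_0,\pi_0\) of \(\Sel(K_0)\).
By theorem \ref{t:Lower}, there is \(\xi_0\in T_0(\Q)/3\), unramified outside \(3\),
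with \(\xi_0^\ast=j(\pi_0)\).
Choose a prime \(y_0\notin\Sigma_0\) which splits completely in \(E_0\),
and a prime \(\yy_0\) of \(k\) above it.
We claim that \(\xi_0\) has a representative \(\gamma_0\in T_0(\Q)\) with two properties.
\begin{itemize}
\item
At \(p_0\), \(\gamma_0\) is a unit which generates \(\mathcal{O}(E_0)\otimes\Z_{p_0}\)
as an algebra over \(\mathcal{O}(k)\otimes\Z_{p_0}\).
\item
At \(\yy_0\), \(\gamma_0=(t_1,t_2,t_3)\), where \(t_1\) has valuation \(3\)
and \(t_2,t_3\) are units which are incongruent modulo \(y_0\).
\end{itemize}
Both conditions are open.
By weak approximation, it suffices to satisfy them by local representatives of \(\xi_0\).
As \(\xi_0\) is unramified at both primes, we may start from units.
At \(\yy_0\), multiply by the cube \((y_0^3,1,\pm 1)\) with a suitable sign.

At \(p_0\), put \(\mathfrak{o}=\mathcal{O}(k)/p_0\).
The prime \(p_0\) is ramified, but not totally ramified, in \(L_0\).
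So \(\mathcal{O}(E_0)/p_0\simeq\mathfrak{o}\times\mathfrak{o}\lbrack\varepsilon\rbrack\)
with \(\varepsilon^2=0\) and \(\bar\varepsilon=\varepsilon\).
By Hensel's lemma, \(T_0(\Z_{p_0})\) maps onto the group of elements
\[\bigl(\alpha,\ \beta(1+n\sqrt{-3}\,\varepsilon)\bigr)\qquad
\text{with }\alpha,\beta\in\mathfrak{o},\ \alpha\bar\alpha=\beta\bar\beta=1,\ n\in\F_{p_0}.\]
Such an element generates the algebra over \(\mathfrak{o}\) if \(\alpha\ne\beta\) and \(n\ne 0\),
since then \(\alpha-\beta\) is a unit.
Multiplication by cubes allows us to replace \(\alpha\) by \(-\alpha\) and to change \(n\) arbitrarily.
The claim follows by Nakayama's lemma.
In particular, \(E_0=k(\gamma_0)\).

\item
\textit{The data} (D1), (D2), (D4).
Let \(\mathfrak{d}\) be the different of \(L_0\).
Choose a totally positive \(b\) such that \(b\mathfrak{d}\) is prime to \(p_0y_0\).
Then \(\mathcal{O}(E_0)\) is self-dual at \(p_0\) and \(y_0\).
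By theorem \ref{t:Upper}, there are coroot elements \(a_1,a_2\)
at distinct primes \(\ell_1,\ell_2\notin\lbrace 3,p_0,y_0\rbrace\) which generate \(C(L_0)/3\).
The group
\[U=T_0(\Q)\cap A\,T_0^0\]
consists of units outside \(\ell_1\ell_2\), so it is finitely generated.

Choose \(\Sigma\supset\Sigma_0\cup\lbrace\ell_1,\ell_2\rbrace\) with \(p_0,y_0\notin\Sigma\),
so large that (D2) and the following conditions hold.
\begin{itemize}
\item[(i)]
For \(p\notin\Sigma\cup\lbrace y_0\rbrace\),
\(\gamma_0\) is a unit which generates \(\mathcal{O}(E_0)\otimes\Z_p\) over \(\mathcal{O}(k)\otimes\Z_p\).
\item[(ii)]
\(\xi_{0,p}^\ast\ne 0\) for some \(p\in\Sigma\).
\item[(iii)]
For each \(L\in\mathcal{F}\) with \(L\not\simeq L_0\), we have \(L_p\not\simeq L_{0,p}\) for some \(p\in\Sigma\).
\item[(iv)]
If \(u\in U\) is a cube in \(T_0(\Q_p)\) for all \(p\in\Sigma\setminus\lbrace\ell_1,\ell_2\rbrace\),
then \(u\) is a cube in \(T_0(\Q)\).
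\end{itemize}
The property in (i) holds at \(p_0\) and at almost all primes.
For the other conditions, Chebotarev's theorem provides infinitely many suitable primes.
For (ii), take \(p\) with \(\psi_{0,p}=0\) and \(\pi_{0,p}\ne 0\).
For (iii), non-isomorphic cubic fields have different Galois closures.
For (iv), the image of \(U\) in \(T_0(\Q)/3\) is a finite group of Galois characters of \(L_0\).

\item
\textit{The homomorphism \(\lambda\).}
For \(u\in U\), let \(a(u)\) be the unique element of \(A\) with \(a(u)u^{-1}\in T_0^0\),
and let \(z(u)\in Z^0\) be the component at \(\Sigma\) of \(a(u)u^{-1}\).
The kernel of the homomorphism \(u\mapsto a(u)\) consists of roots of unity of \(E_0\).
These lie in \(k\), so the kernel is \(\mu\).
The image has finite index in \(A\), because \(C(L_0)\) is finite.
Thus \(U/\mu\simeq\Z^2\).

We claim that \(z\) induces an injection \(U/3\to Z^0/3\).
Suppose that \(z(u)\) is a cube in \(Z^0\).
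By (iv), \(u=v^3\) with \(v\in T_0(\Q)\).
Comparing valuations, we see that \(a(u)=a^3\) with \(a\in A\),
and that \(av^{-1}\in T_0(\Z_p)\) for all \(p\ne 3\).
At \(3\), the element \(v^3\) is the cube of an element of the \(3\)-component of \(Z^0\).
The \(3\)-torsion of \(T_0(\Q_3)\) is the global group \(\mu_3\), since \(L_0\) is admissible.
So \(v\) lies in that component after multiplication by a cube root of unity.
Then \(v\in U\), as claimed.

As \(z(\mu)=\mu\), the plane \(U/\mu U^3\) embeds in the finite \(\F_3\)-vector space \(Z^0/\mu(Z^0)^3\).
We choose \(\lambda\) as in (D5) such that
\begin{equation}
\label{e:Lambda}
\lambda\circ z:\ U/\mu U^3\longrightarrow\F_3^2\quad\text{ is an isomorphism.}
\end{equation}

\item
\textit{The set \(W\).}
For \(p\in\Sigma\), let \(W_p\) be a compact open neighbourhood of \(\gamma_0\) in \(\gamma_0\,T_0(\Q_p)^3\).
If it is small, then (D3) holds.
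Indeed, two generators with the same characteristic polynomial differ by one of
the finitely many automorphisms of \(E_{0,p}\) over \(k_p\),
and only the identity fixes \(\gamma_0\).
Since \(\Omega(\yy_0)\) is finite,
the closed chains at \(\yy_0\) give only finitely many characteristic polynomials.
We shrink \(W\) until only that of \(\gamma_0\) can occur.

There is a closed chain \(\eta_0=(\gamma_0,1,\Lambda_0,\ldots,\Lambda_3)\) at \(\yy_0\),
in which \(\Lambda_0\) is given by \(\mathcal{O}(E_0)\)
and the \(\yy_0\)-component of \(\Lambda_i\) is \(y_0^i\Z_{y_0}\times\Z_{y_0}\times\Z_{y_0}\).

\item
\textit{The value \(w(\yy_0)\).}
We show that \(\Omega(\yy_0)\) is the orbit of \(\eta_0\) under \(T_0(\Af)\).
Let \((\gamma,g,\Lambda_0^\prime,\ldots,\Lambda_3^\prime)\) be a closed chain at \(\yy_0\).
By (D3), \(g^{-1}\gamma g=\gamma_0\).
Letting \(\gamma_0\) act as \(\gamma\) makes \(V\) a line over \(E_0\).
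After the choice of a basis, the Hermitian form becomes
\(\mathrm{Tr}_{E_0\vert k}(b^\prime v\overline{v^\prime})\) with a totally positive \(b^\prime\in L_0\).
The elements \(\gamma\) and \(\gamma_0\) are conjugate in \(\GG(F)\)
if and only if \(b^\prime/b\) is a norm from \(E_0\otimes F\) to \(L_0\otimes F\).

This holds at the primes of \(\Sigma\) and at infinity,
and it holds at \(y_0\), where every element is a norm.
At any other prime \(p\), the lattice \(\Lambda_{0,p}^\prime\) is stable under \(\gamma\),
so it is a fractional ideal \(\mathfrak{a}\) by (i).
Self-duality means that \(b^\prime\mathfrak{a}\bar{\mathfrak{a}}\mathfrak{d}\) is trivial at \(p\),
and so is \(b\mathfrak{d}\).
Thus \(b^\prime/b\) is a norm times a unit.
Units are norms, because \(E_0\vert L_0\) is unramified above \(p\).
By Hasse's norm theorem, we may assume \(\gamma=\gamma_0\), and then \(g\in Z\).

Now \(\mathfrak{a}\bar{\mathfrak{a}}=1\) at each \(p\notin\Sigma\cup\lbrace y_0\rbrace\),
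so \(\mathfrak{a}\) is generated by an element of \(T_0(\Q_p)\).
At \(\yy_0\), the numbers \(t_1,t_2,t_3\) are pairwise incongruent,
so they generate the ring \(\Z_{y_0}^3\).
The \(\yy_0\)-component of \(\Lambda_0^\prime\) is mapped into itself by \(\gamma_0\),
hence it is a fractional ideal, too.
After applying an element of \(T_0(\Af)\), we have \(g=1\) and \(\Lambda_0^\prime=\Lambda_0\).
At \(\yy_0\), the quotient \(\Lambda_0/\gamma_0\Lambda_0\) is cyclic,
so the intermediate lattices are unique, and the chain is \(\eta_0\).

All lattices of \(\eta_0\) are fractional ideals.
Hence its stabiliser in \(T_0(\Af)\), as a point of \(\Omega(\yy_0)\), is \(T_0(\Q)T_0^0\).
In \eqref{e:Orbit} we thus have \(C_O=C(L_0)\), and the index is prime to \(3\) by the choice of \(a_1,a_2\).
Moreover, \(A_{\eta_0}=a(U)\) and \(\eta_0\,a(u)=\eta_0\,z(u)\) for \(u\in U\).
So \(R(\eta_0)\ne 0\) by \eqref{e:Lambda}.
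We conclude that
\[w(\yy_0)\ne 0.\]

\item
\textit{The contradiction.}
Let \(k^\prime\) be the field of theorem \ref{t:Frob} and \(N_0\) the Galois closure of \(L_0\).
The extension \(N_0k\vert k\) has Galois group \(S_3\).
Each of its non-trivial Galois subextensions contains \(K_0^+k\), which is ramified above \(p_0\).
Since \(p_0\notin\Sigma\), it follows that \(k^\prime\cap N_0k=k\).
By Chebotarev's theorem, there is a prime \(\yy\), above a split prime \(y\notin\Sigma\),
which has the same Frobenius class as \(\yy_0\) in \(k^\prime\) and Frobenius of order \(3\) in \(N_0k\).
Then \(y\) is inert in \(L_0\), and \(w(\yy)=w(\yy_0)\ne 0\).

Let \(\gamma\) and \(L\) be as in theorem \ref{t:Nonzero}, and let \(K\) be the mirror pair of \(L\).
By theorem \ref{t:Upper}, we have \(\psi_L\in\Sel(K)\) and \(r^-(K)\le 2\).
Let \(\xi\) be the class of \(\gamma\) in \(T(\Q)/3\).
For \(p\in\Sigma\), the isomorphism \(L_p\simeq L_{0,p}\) identifies \(K_p^+\) with \(K_{0,p}^+\)
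and \(\psi_{L,p}\) with \(\psi_{0,p}\).
It also identifies \(\xi_p\) with \(\xi_{0,p}\), since \(W_p\subset\gamma_0\,T_0(\Q_p)^3\).
Together with theorem \ref{t:Nonzero}, this shows that \(\xi\) is unramified outside \(3\)
and that \(\xi_3^\ast=j(\pi_{0,3})\).

By theorem \ref{t:Lower}, there is \(\pi\in\Sel(K)\) with \(j(\pi)=\xi^\ast\) and \(\pi_3=\pi_{0,3}\).
By (ii), \(\xi^\ast\ne 0\), so \(\pi\) is not a multiple of \(\psi_L\).
Hence \(r^-(K)=2\), and \(\psi_L,\pi\) is a basis of \(\Sel(K)\).
It has the same localisation at \(3\) as the basis \(\psi_0,\pi_0\) of \(\Sel(K_0)\).
The subspaces of classes unramified at \(3\) therefore have the same dimension,
that is, \(r^+(K)=r^+(K_0)\).

Thus \(L\in\mathcal{F}\), and (iii) gives \(L\simeq L_0\).
But \(y\) is inert in \(L_0\) and not inert in \(L\).
\qedhere

\end{enumerate}
\end{proof}


\section{Complex and real quadratic fields of \(3\)-class rank two}
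\label{s:Ex}

It remains to exhibit mirror pairs which satisfy the hypotheses of theorem \ref{t:Prop}.
Two of them are listed in table \ref{tab:Seeds} and verified in the following examples.

\renewcommand{\arraystretch}{1.2}
\begin{table}[ht]
\caption{Initial fields for theorem \ref{t:Prop}}
\label{tab:Seeds}
\begin{center}
\begin{tabular}{|rr|l|l|r|c|}
\hline
 \(d(K_0^+)\) & \(d(K_0^-)\) & polynomial of \(L_0\) & \(3\) in \(L_0\) & \(p_0\) & \((r^+,r^-)\) \\
\hline
 \(12\,081\) & \(-4\,027\) & \(x^3-39x-69\) & totally ramified & \(4\,027\) & \((1,2)\) \\
 \(42\,817\) & \(-128\,451\) & \(x^3-61x-179\) & inert & \(47\) & \((2,2)\) \\
\hline
\end{tabular}
\end{center}
\end{table}

\begin{example}
\label{ex:Complex}
The field \(K_0^-=\Q(\sqrt{-4027})\) has a \(3\)-class group of type \((3,3)\) \cite{SoTa}.
The polynomial \(x^3-39x-69\) is Eisenstein at \(3\) and has discriminant \(3^3\cdot 4027\),
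where \(4027\) is prime.
So it defines a cubic field \(L_0\) with mirror pair \(K_0\),
in which \(3\) is the only totally ramified prime.
Since \(3\) is inert in \(K_0^-\), every class in \(\HH^1(\Q_3,M)\) is flat.
Hence \(\psi_{L_0}\in\Sel(K_0)\).
This class is ramified at \(3\), so \(r^+<r^-=2\), and the mirror theorem gives \(r^+=1\).
\end{example}

\begin{example}
\label{ex:Real}
The polynomials \(x^3-61x-179\) and \(x^3-25x-27\) are irreducible modulo \(2\),
and both have the squarefree discriminant \(42\,817=47\cdot 911\).
Modulo \(3\), the first is irreducible and the second has three distinct roots.
They define two non-isomorphic cubic fields without totally ramified primes.
So \(K_0^+=\Q(\sqrt{42817})\) has \(r^+\ge 2\),
and the first field \(L_0\) satisfies \(\psi_{L_0}\in\Sel(K_0)\).
According to Buell \cite{Bu},
a complex quadratic field with discriminant greater than \(-3\,321\,607\) has \(3\)-class rank at most two.
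Therefore \(r^+=r^-=2\).
\end{example}

Theorem \ref{t:Prop}, applied to these two examples, gives our main result.

\begin{theorem}
\label{t:Main}
For each of the pairs \((1,2)\) and \((2,2)\),
there are infinitely many fundamental discriminants \(D>0\) for which
\[\bigl(\mathrm{r}_3(\Q(\sqrt{D})),\ \mathrm{r}_3(\Q(\sqrt{-3D}))\bigr)\]
is equal to that pair.
In particular, infinitely many complex quadratic fields and infinitely many real quadratic fields
have \(3\)-class rank exactly two.
\end{theorem}

\begin{corollary}
\label{c:Main}
There are infinitely many negative and infinitely many positive fundamental discriminants \(d\)
with the following properties.
\begin{enumerate}
\item
Up to isomorphism, there are exactly four cubic fields \(L_1,\ldots,L_4\) of discriminant \(d\).
\item
The \(3\)-class groups of \(L_1,\ldots,L_4\) are cyclic and non-trivial.
\item
The second \(3\)-class group \(G\) of \(K=\Q(\sqrt{d})\) is non-abelian and has two generators.
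\end{enumerate}
\end{corollary}

\begin{proof}
Let \(\mathrm{r}_3(K)=2\).
By Hasse \cite{Ha}, the cubic fields of discriminant \(d\) correspond to
the \(\frac{3^2-1}{2}=4\) unramified cyclic cubic extensions \(N_i\) of \(K\).
By Gerth \cite[Th.3.4]{Ge}, \(\mathrm{r}_3(L_i)=\mathrm{r}_3(K)-1=1\).
Burnside's basis theorem shows that \(G\) has two generators.
The class number relation of Scholz \cite{So2} gives
\(\mathrm{h}_3(N_i)\ge\frac{1}{9}\mathrm{h}_3(K)\,\mathrm{h}_3(L_i)^2\ge\mathrm{h}_3(K)\)
for the \(3\)-class numbers,
whereas an abelian group \(G\) would give \(\mathrm{h}_3(N_i)=\frac{1}{3}\mathrm{h}_3(K)\).
\end{proof}


\section{Final remarks}
\label{s:Final}

The proof determines the \(3\)-class rank, but not the orders of the two cyclic factors of the \(3\)-class group.
Thus we do not prove that the type \((3,3)\), or any of the individual principalisation types tabulated in \cite{Ma},
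occurs infinitely often.
Nor do we obtain the positive density predicted in \cite{CoLe}.

The restriction to the prime \(3\) comes from the filtration of the module \(P\).
The symmetric group \(S_3\) is both the Weyl group of \(\mathrm{U}(3)\)
and the absolute group \(\Gal(N\vert\Q)\) of an unramified cyclic cubic extension \(N\) of a quadratic field.
For this reason a single element \(\gamma\) of the unitary group yields two classes in \(\Sel(K)\),
one from the field which it generates and one from its own class modulo cubes.


\end{document}
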